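\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\ud}{\,\mathrm d}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cB}{\mathcal B}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}

\begin{document}
\title[Bubbling and soliton resolution for the heat flow]{Unconditional Bubbling and Failure of Soliton Resolution for the Energy-Critical Heat Flow}
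\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a solution of the energy-critical nonlinear heat flow in dimension $d\geq3$ is bounded in $\dot H^1$ unless it blows up in finite time with energy tending to $-\infty$. This removes the a priori bound from Aryan's bubbling theorem and gives soliton resolution, with continuous parameters, for nonnegative data. We then disprove the Soliton Resolution Conjecture with time-independent profiles for sign-changing data in dimensions $3\leq d\leq6$. We construct a global solution whose $\omega$-limit set is an arc of stationary solutions, uncountably many of which are pairwise unrelated by the symmetries of the flow.
\end{abstract}
\maketitle

\section{Introduction}
\subsection{Problem Setting}
Let $d\geq3$, $p=\frac{d+2}{d-2}$ and $f(u)=|u|^{p-1}u$. We consider the Cauchy problem
\begin{equation}\label{eq:NLH}
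\partial_tu=\Delta u+f(u),\qquad u(0)=u_0\in\dot H^1(\R^d),
\end{equation}
and write $T_+\in(0,\infty]$ for the maximal time of existence. The energy
\[
E(u)=\frac12\int_{\R^d}|\nabla u|^2\ud x-\frac1{p+1}\int_{\R^d}|u|^{p+1}\ud x
\]
satisfies
\begin{equation}\label{eq:energy}
E(u(t))+\int_0^t\|\partial_tu\|_{2}^2\ud\tau=E(u_0),
\end{equation}
so $E_+:=\lim_{t\to T_+}E(u(t))$ exists in $[-\infty,\infty)$.

A \emph{bubble} is a nonzero solution $W\in\dot H^1$ of $\Delta W+f(W)=0$. The positive bubbles are the translates and rescalings of $\widetilde W(x)=(1+\frac{|x|^2}{d(d-2)})^{-\frac{d-2}2}$. We write
\[
W[a,\lambda](x)=\lambda^{-\frac{d-2}2}W\Big(\frac{x-a}{\lambda}\Big).
\]
Two bubbles $W,W'$ are \emph{equivalent} if a symmetry of \eqref{eq:NLH} maps one to the other, that is, if $W'=\pm(W\circ O)[a,\lambda]$ with $O$ orthogonal. Parameters $(a_j,\lambda_j)$ depending on $n$ or on $t$ are \emph{orthogonal} if
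\[
\frac{\lambda_j}{\lambda_k}+\frac{\lambda_k}{\lambda_j}+\frac{|a_j-a_k|}{\lambda_j}\to\infty\qquad\text{for all }j\neq k.
\]
Finally, we put $R(t)=\sqrt t$ if $T_+=\infty$ and $R(t)=\sqrt{T_+-t}$ if $T_+<\infty$.

\subsection{Statement of the Main Results}
\begin{defn}\label{def:bubbling}
A solution $u$ \emph{decomposes into bubbles} if there are $u^*\in\dot H^1$ and a nonempty finite set $\cS\subset\R^d$, with $u^*=0$ and $\cS=\{0\}$ when $T_+=\infty$, for which the following holds. Every sequence $t_n\to T_+$ has a subsequence along which
\begin{equation}\label{eq:decomp}
u(t_n)=u^*+\sum_{j=1}^JW_j[a_{j,n},\lambda_{j,n}]+o_{\dot H^1}(1),\qquad\frac{\dist(a_{j,n},\cS)+\lambda_{j,n}}{R(t_n)}\to0,
\end{equation}
for some $J\geq0$, bubbles $W_j$ and orthogonal parameters.
\end{defn}

Aryan \cite{Aryan} proved that $u$ decomposes into bubbles provided that $\sup_{t<T_+}\|\nabla u(t)\|_2<\infty$. His theorem leaves two questions open: whether this bound has to be assumed, and whether the $W_j$ can be chosen independently of the sequence. Our first result answers the first question.

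\begin{thm}[Bubbling without an a priori bound]\label{thm:A}
Let $d\geq3$ and $u_0\in\dot H^1(\R^d)$. Exactly one of the following holds.

$\mathrm{(i)}$ $T_+<\infty$ and $E(u(t))\to-\infty$ as $t\to T_+$.

$\mathrm{(ii)}$ $\sup_{t<T_+}\|\nabla u(t)\|_2\leq C(d,\|\nabla u_0\|_2,E_+)<\infty$, and $u$ decomposes into bubbles.

\noindent If $T_+=\infty$, then $E_+\geq0$ and the constant depends only on $d$ and $\|\nabla u_0\|_2$.
\end{thm}

\begin{cor}[Soliton resolution for nonnegative data]\label{cor:B}
Let $d\geq3$ and $0\leq u_0\in\dot H^1(\R^d)$. Suppose that $T_+=\infty$ or, more generally, that $E_+>-\infty$. Then there are $J\geq0$, points $x_j\in\cS$, and continuous orthogonal parameters $a_j(t),\lambda_j(t)$ such that, as $t\to T_+$,
\[
u(t)=u^*+\sum_{j=1}^J\widetilde W[a_j(t),\lambda_j(t)]+o_{\dot H^1}(1),\qquad\frac{|a_j(t)-x_j|+\lambda_j(t)}{R(t)}\to0.
\]
\end{cor}

The second question is the Soliton Resolution Conjecture. We state it in a weak form, which allows every symmetry of the flow and requires no continuity of the parameters.

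\begin{defn}\label{def:SR}
A solution $u$ satisfies \emph{soliton resolution} if there are $u^*\in\dot H^1$ (with $u^*=0$ when $T_+=\infty$), fixed bubbles $W_1,\dots,W_J$, signs $\iota_j(t)$, orthogonal matrices $O_j(t)$ and orthogonal parameters such that, as $t\to T_+$,
\begin{equation}\label{eq:SR}
u(t)=u^*+\sum_{j=1}^J\iota_j(t)\,(W_j\circ O_j(t))[a_j(t),\lambda_j(t)]+o_{\dot H^1}(1).
\end{equation}
\end{defn}

The stationary equation, unlike the flow, is invariant under the whole M\"obius group, which includes the Kelvin transform. Following \cite{DKM}, a bubble $Q$ is \emph{nondegenerate} if the kernel of $-\Delta-f'(Q)$ in $\dot H^1$ is the tangent space at $Q$ to its M\"obius orbit. Musso and Wei \cite{MW} proved that nondegenerate sign-changing bubbles exist in a range of dimensions that includes $3\leq d\leq6$. Their examples are the crown solutions of \cite{dPMPP}.

\begin{thm}[Failure of soliton resolution]\label{thm:C}
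Let $3\leq d\leq6$ and let $Q$ be a nondegenerate sign-changing bubble. There is a bubble $Q_0$ in the M\"obius orbit of $Q$ such that, for every $\varepsilon>0$, equation \eqref{eq:NLH} has a global solution $u$ with the following properties.

$\mathrm{(i)}$ $\sup_{t\geq0}\|u(t)-Q_0\|_{\dot H^1}\leq\varepsilon$, and $\{u(t):t\geq0\}$ is relatively compact in $\dot H^1$.

$\mathrm{(ii)}$ The $\omega$-limit set of $u$ is an arc of bubbles $\{W^b:b_-\leq b\leq b_+\}$, where $b_-<0<b_+$ and
\[
\lim_{|x|\to\infty}|x|^{d-2}W^b(x)=b.
\]

$\mathrm{(iii)}$ This arc contains uncountably many pairwise inequivalent bubbles, and $u$ does not satisfy soliton resolution.
\end{thm}

Thus, for $3\leq d\leq6$, the passage to a subsequence in \eqref{eq:decomp} cannot be avoided, even for a single bubble, and the sign condition in Corollary~\ref{cor:B} cannot be dropped.

\begin{rem}
We do not decide whether soliton resolution holds for $d\geq7$, or for finite-time blowup in dimensions $3\leq d\leq5$. The bubbles $W^b$ lie in one M\"obius orbit, so the still weaker conjecture in which profiles may be modulated by arbitrary M\"obius maps also remains open.
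\end{rem}

\subsection{Background and Motivation}
Bubble decompositions along well-chosen sequences of times go back to the compactness theorem of Struwe \cite{Struwe}. Arbitrary sequences were treated by Jendrej--Lawrie--Schlag \cite{JLS} for the harmonic map heat flow. For \eqref{eq:NLH} they were treated by Ishiwata \cite{Ishiwata}, for global solutions and with a remainder small in $L^{p+1}$, and by Aryan \cite{Aryan}. Soliton resolution is known for $\dot H^1$-bounded solutions that are radial \cite{AryanRad} or nonnegative \cite{Aryan}. In the nonnegative case \cite{Aryan} does not provide continuous parameters. For $d\geq7$, Collot--Merle--Rapha\"el \cite{CMR} classified the dynamics near $\widetilde W$, and Kim--Merle \cite{KM} obtained rigidity results for several copies of $\pm\widetilde W$.

Two parts of Theorem~\ref{thm:A} were known. Ishiwata proved that global solutions with data in $H^1$ are bounded in $\dot H^1$; see \cite{Ishiwata} and the discussion in \cite{KM}. Miura--Takahashi--Zhou \cite{MTZ} proved that, for $d\geq6$, every finite-time blowup solution is in case (i). Their conclusion is false for $d=3,4,5$, where blowup with bounded energy occurs; see \cite{Schweyer} and the references in \cite{MTZ}. The new content of Theorem~\ref{thm:A} is the finite-time case in these three dimensions, the global case for all $\dot H^1$ data, and the uniformity of the bound.

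Theorem~\ref{thm:C} builds on the observation that, in low dimensions, a slowly decaying tail changes the scale of a bubble. This was predicted by Fila--King \cite{FK} and proved, among others, in \cite{dPMW,WZZ}. A tail can also move the center \cite{HZ}. Oscillating tails were used by Pol\'a\v cik--Yanagida \cite{PY} in the supercritical case, by Gustafson--Nakanishi--Tsai \cite{GNT} for equivariant harmonic maps, and by Harada \cite{Harada} for \eqref{eq:NLH} with $d=6$. In these works the profile moves only by symmetries of the flow. We use the tail to move it in a direction that is not a symmetry. For the harmonic map heat flow, Topping \cite{Topping} found nonunique bubbles for a specially constructed target. For the three-dimensional quintic wave equation, a counterexample to soliton resolution with fixed profiles was recently given by Chen--Holmer--Shen \cite{CHS}. We do not use these results.

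\subsection{Proof Sketch}
For Theorem~\ref{thm:A} we prove that
\[
\|u(t)\|_{p+1}^{p+1}\leq\Big(1+\frac1d\Big)\|\nabla u(t)\|_2^2+C,
\]
which makes the energy coercive along the orbit. We write both norms in terms of the heat extension of $u(t)$. Where this extension is small we use the pointwise argument of Hedberg \cite{Hedberg}. Where it is large we compare $u(t)$, at scale $\sqrt\sigma$, with its average over $[t-2\sigma,t-\sigma]$. The error is controlled by the dissipation and by the monotonicity formula of Giga--Kohn \cite{GK}.

For Theorem~\ref{thm:C} we send a regular point of the nodal set of $Q$ to infinity. Near the resulting bubble $Q_0$, the coefficient of $|x|^{2-d}$ is a coordinate $\theta_0$ on the M\"obius orbit, and no symmetry of the flow changes whether it vanishes. We look for
\[
u=e^{-|x|^2/4t}\,Q_{\theta(t)}+v+\eta,
\]
where $v$ is a small outer solution that forces $\theta_0(t)$ to follow a multiple of $\sin\log\log t$. Such a $v$ has finite energy when $d\leq6$. We control $\eta$ in the Gaussian space of Escobedo--Kavian \cite{EK}, after projecting off the kernel, and we correct the modulation parameters in the spirit of \cite{RR}. The unstable directions are removed by a topological argument as in \cite{CMM}.

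\subsection{Notation and Conventions}
\begin{itemize}
\item $\|\cdot\|_r$ is the norm of $L^r(\R^d)$, $\la\cdot,\cdot\ra$ is the $L^2$ pairing, and $q=\frac{2d}{d+2}$ is the exponent dual to $p+1$.
\item $\jx=(1+|x|^2)^{1/2}$, $B_R=\{|x|<R\}$ and $\chi=\chi(t,x)=e^{-|x|^2/4t}$.
\item A dot denotes the derivative in $t$, and $\delta_{jk}$ is the Kronecker symbol.
\item $A\lesssim B$ means $A\leq CB$, and $A\simeq B$ means $A\lesssim B\lesssim A$. In Sections~\ref{sec:stationary} and~\ref{sec:construction} these constants depend only on $d$ and $Q$.
\end{itemize}

\section{Preliminaries}
\subsection{Properties of Stationary Solutions}\label{sec:stationary}
In this subsection $3\leq d\leq6$, so that $p\geq2$. Let $h^*(y)=|y|^{2-d}h(y/|y|^2)$ be the Kelvin transform. Let $X^k$ be the space of functions $h$ such that $h$ and $h^*$ are both $C^k$ on $\overline{B_2}$. Stereographic projection identifies $X^k$ with $C^k(\mathbb S^d)$. Put $m(h)=h^*(0)$. For $h\in X^1$ and $|x|\geq1$ we have $|\nabla h|\lesssim|x|^{1-d}$ and
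\begin{equation}\label{eq:tail1}
h=m(h)|x|^{2-d}+O(|x|^{1-d}),\qquad x\cdot\nabla h=(2-d)m(h)|x|^{2-d}+O(|x|^{1-d}),
\end{equation}
with constants proportional to $\|h\|_{X^1}$. For $h\in X^2$ we have, more precisely,
\begin{equation}\label{eq:tail2}
h=m(h)|x|^{2-d}+\nabla h^*(0)\cdot x\,|x|^{-d}+O(|x|^{-d}).
\end{equation}
The middle term is odd. Hence, for $h,h'\in X^2$, the mean of $hh'-m(h)m(h')|x|^{4-2d}$ over the sphere of radius $r\geq1$ is $O(r^{2-2d})$. It follows that
\[
H(h,h')=\lim_{R\to\infty}\int_{B_R}\big(hh'-m(h)m(h')\mathbf 1_{\{|x|>1\}}|x|^{4-2d}\big)\ud x
\]
is a bounded bilinear form on $X^2$. For $d\geq5$ it is also bounded on $X^0$.

\begin{lem}[Coordinates on the orbit]\label{lem:chart}
Let $Q$ be a nondegenerate sign-changing bubble. Its M\"obius orbit contains a family $Q_\theta$, with $\theta=(\theta_0,\theta')\in\R\times\R^N$ and $|\theta|\leq\delta_0$, with the following properties. Here $Z_j=\partial_{\theta_j}Q_\theta$ and $L_\theta=-\Delta-f'(Q_\theta)$.

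$\mathrm{(a)}$ The map $\theta\mapsto Q_\theta$ is $C^1$ into $X^2$ and $C^2$ into $X^1$, and $Z_0,\dots,Z_N$ is a basis of the kernel of $L_\theta$ in $\dot H^1$.

$\mathrm{(b)}$ $m(Q_\theta)=\theta_0$.

$\mathrm{(c)}$ The functions $H_{jk}(\theta)=H(Z_j,Z_k)$ are $C^1$, and $H_{0j}=0$ for $j\geq1$.
\end{lem}
\begin{proof}
Elliptic regularity on $\mathbb S^d$ gives $Q\in X^3$, and $Q\in X^k$ for all $k$ if $d=3,4$. Choose a ball in $\{Q>0\}$ that touches the nodal set. By Hopf's lemma, $\nabla Q\neq0$ at the point of contact. We translate this point to the origin and let $Q_0$ be the Kelvin transform of the translate. Then $m(Q_0)=0$. Translating $Q_0^*$ shows that $m$ has nonzero differential along the orbit at $Q_0$.

Parametrize the orbit near $Q_0$ by exponentiating a complement of the Lie algebra of the stabilizer. This parametrization is $C^{3-k}$ into $X^k$, and it is smooth if $d=3,4$. Nondegeneracy is M\"obius invariant, so (a) holds. Taking $m$ as the first coordinate gives (b). In these coordinates the $H_{jk}$ are $C^2$.

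For $j\geq1$ we have $m(Z_j)=0$, so $Z_j\in L^2$ and $(H_{jk})_{j,k\geq1}$ is a positive definite Gram matrix. Hence there is a unique $C^2$ vector field $V=\partial_{\theta_0}+\sum_{j\geq1}V_j\partial_{\theta_j}$ with $H_{0k}+\sum_{j\geq1}V_jH_{jk}=0$ for all $k\geq1$. The change of coordinates $(\theta_0,\theta')\mapsto\exp(\theta_0V)(0,\theta')$ is $C^2$, preserves (a) and (b), and gives (c).
\end{proof}

By (b) we have $m(Z_j)=\delta_{j0}$ and $m(\partial_{\theta_k}Z_l)=0$. Therefore
\begin{equation}\label{eq:decay}
|Q_\theta|+|Z_0|\lesssim\jx^{2-d},\qquad|Z_j|+|\partial_{\theta_k}Z_l|\lesssim\jx^{1-d}\quad(j\geq1,\ k,l\geq0).
\end{equation}
Both $E(Q_\theta)$ and $\|Q_\theta\|_{p+1}$ are constant in $\theta$. In particular $\la f(Q_\theta),Z_j\ra=0$. Define
\[
G_{jk}(t,\theta)=\int\chi Z_jZ_k\ud x,\qquad g(t)=\int_{|x|>1}\chi\,|x|^{4-2d}\ud x.
\]
The function $g$ is increasing, and for large $t$ a direct computation gives
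\begin{equation}\label{eq:g}
\begin{aligned}
&g=4\pi\sqrt{\pi t}+O(1),&&\dot g=g/(2t)+O(1/t)&&(d=3),\\
&g=\pi^2\log t+O(1),&&\dot g=O(1/t)&&(d=4),\\
&g\simeq1,&&\dot g=O(t^{-3/2})&&(d=5,6).
\end{aligned}
\end{equation}

\begin{lem}[The Gram matrix]\label{lem:gram}
For large $t$ and $|\theta|\leq\delta_0$,
\begin{gather}
G_{jk}=\delta_{j0}\delta_{k0}\,g+H_{jk}+O(t^{-1/2}),\qquad g+H_{00}\simeq g,\label{eq:G1}\\
\partial_tG_{jk}=\delta_{j0}\delta_{k0}\,\dot g+O(t^{-3/2}),\qquad\la Q_\theta\,\partial_t\chi,Z_j\ra=\delta_{j0}\,\theta_0\dot g+O(t^{-3/2}).\label{eq:G2}
\end{gather}
Moreover, for every $\gamma\in\R^{N+1}$,
\begin{equation}\label{eq:G3}
|\gamma|\lesssim\frac{|(G\gamma)_0|}{g}+\sum_{j\geq1}|(G\gamma)_j|,\qquad\gamma^T(\partial_tG)\gamma\leq\frac1t\,\gamma^TG\gamma.
\end{equation}
\end{lem}
\begin{proof}
The three expansions follow from the bound on spherical means after \eqref{eq:tail2}, together with
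\[
\int(1-\chi)\jx^{2-2d}\ud x\lesssim t^{-1/2},\qquad\int\partial_t\chi\,\jx^{2-2d}\ud x\lesssim t^{-3/2}.
\]
If $d\leq4$, then $g\to\infty$. If $d\geq5$, then $g+H_{00}\to\|Z_0\|_2^2$. In both cases $g+H_{00}\simeq g$. By Lemma~\ref{lem:chart}(c), $G$ is block diagonal up to $O(t^{-1/2})$, with blocks $g+H_{00}$ and $(H_{jk})_{j,k\geq1}$. This gives the first bound in \eqref{eq:G3}. The second follows because $\limsup_{t\to\infty}t\dot g/(g+H_{00})\leq\frac12$ by \eqref{eq:g}.
\end{proof}

The potential $f'(Q_0)$ is bounded and $O(\jx^{-4})$, and $\la L_0Q_0,Q_0\ra<0$. Hence $L_0$ has finitely many negative eigenvalues $-e_1,\dots,-e_n$, with $n\geq1$. Let $Y_1,\dots,Y_n$ be corresponding orthonormal eigenfunctions. They decay exponentially and are orthogonal to the $Z_j|_{\theta=0}$. Fix $\Psi_0,\dots,\Psi_N\in C_c^\infty$ with $\la Z_j|_{\theta=0},\Psi_k\ra=\delta_{jk}$.

\begin{lem}[Coercivity]\label{lem:coercive}
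After decreasing $\delta_0$, there are $C_0,c_0,c_1>0$ such that, for $|\theta|\leq\delta_0$ and $h\in\dot H^1$,
\begin{equation}\label{eq:coer1}
\cB_\theta(h):=\la L_\theta h,h\ra+C_0\sum_i\la h,Y_i\ra^2+C_0\sum_j\la h,\Psi_j\ra^2\geq c_0\|\nabla h\|_2^2.
\end{equation}
If in addition $|x|h\in L^2$ and $t$ is large, then
\begin{equation}\label{eq:coer2}
\cB_\theta(h)+\int\frac{|x|^2}{16t^2}h^2\ud x\geq\frac1{2t}\|h\|_2^2+c_1\|\nabla h\|_2^2.
\end{equation}
\end{lem}
\begin{proof}
The form $\cB_\theta(h)-\|\nabla h\|_2^2$ is weakly continuous on $\dot H^1$. Suppose that \eqref{eq:coer1} fails at $\theta=0$ for all $C_0,c_0$. A weak limit then gives $h\neq0$, orthogonal to all $Y_i$ and $\Psi_j$, with $\la L_0h,h\ra\leq0$. The form of $L_0$ is nonnegative on the orthogonal complement of the $Y_i$, so $L_0h=0$. Nondegeneracy and $\la h,\Psi_j\ra=0$ force $h=0$, a contradiction. Small $\theta$ follows from $\|f'(Q_\theta)-f'(Q_0)\|_{d/2}\lesssim|\theta|$.

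Next, there is $R$ such that
\[
\cB_\theta(h)\geq\int_{|x|>R}|\nabla h|^2\ud x-\frac{c_0}8\|\nabla h\|_2^2\qquad\text{for all }h\text{ and }\theta.
\]
Otherwise we find counterexamples with $R_k\to\infty$, $\theta^k\to\theta$, $\|\nabla h_k\|_2=1$ and $h_k\rightharpoonup h$. Lower semicontinuity of the Dirichlet integral on balls then gives $\cB_\theta(h)\leq-c_0/8$, contradicting \eqref{eq:coer1}. For this $R$, integration by parts gives
\[
\int_{|x|>R}\Big(|\nabla h|^2+\frac{|x|^2}{16t^2}h^2\Big)\geq-\frac1{4t}\int_{|x|>R}x\cdot\nabla(h^2)\geq\frac d{4t}\int_{|x|>R}h^2.
\]
Also $\int_{B_R}h^2\lesssim R^2\|\nabla h\|_2^2$. So for large $t$ the left side of \eqref{eq:coer2} is at least $\frac3{4t}\|h\|_2^2-\frac{c_0}4\|\nabla h\|_2^2$. It is also at least $c_0\|\nabla h\|_2^2$. Averaging these bounds with weights $\frac23$ and $\frac13$ gives \eqref{eq:coer2} with $c_1=c_0/6$.
\end{proof}

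\subsection{Known Results on the Nonlinear Heat Flow}\label{sec:known}
Let $d\geq3$. We use the standard local theory; see \cite{BC,CMR} and \cite[Theorem~2.3]{Aryan}. The solution belongs to $C([0,T_+);\dot H^1)$ and satisfies \eqref{eq:energy}. It is classical for $t>0$, with $u$ and $\nabla u$ bounded on compact subintervals of $(0,T_+)$. It depends continuously on $u_0$, and $T_+$ is lower semicontinuous in $u_0$. In particular, a solution that stays sufficiently close in $\dot H^1$ to a given bubble is global. If $u_0$ is bounded, then $u$ is bounded up to $t=0$.

\begin{thm}[{\cite[Theorem~1.1 and Corollary~1.3]{Aryan}}]\label{thm:aryan}
If $\sup_{t<T_+}\|\nabla u(t)\|_2<\infty$, then $u$ decomposes into bubbles. If in addition $u_0\geq0$, then one can take every $W_j=\widetilde W$ in \eqref{eq:decomp}, and $J$ does not depend on the sequence.
\end{thm}

In the next lemma and in Section~\ref{sec:bound} we put $u(s)=u_0$ for $s<0$.

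\begin{lem}\label{lem:GK}
For $0<t<T_+$, $\sigma>0$ and $x_0\in\R^d$,
\begin{equation}\label{eq:morrey}
\frac1\sigma\int_{t-2\sigma}^{t-\sigma}\big(e^{\sigma\Delta}|u(s)|^{p+1}\big)(x_0)\ud s\leq C(d,\|\nabla u_0\|_2)\,\sigma^{-d/2}.
\end{equation}
If $T_+=\infty$, then $E(u(s))\geq0$ for all $s$.
\end{lem}
\begin{proof}
For $0<s<t$ put $\varpi(s,x)=e^{-|x-x_0|^2/4(t-s)}$ and
\[
\cG(s)=\int\Big(\frac{|\nabla u|^2}2-\frac{|u|^{p+1}}{p+1}+\frac{(d-2)u^2}{8(t-s)}\Big)\varpi\ud x,\qquad y(s)=\frac1{t-s}\int u^2\varpi\ud x.
\]
By \cite[Section~2]{GK} (see also \cite[Proposition~23.8]{QS}), $\cG$ is nonincreasing and nonnegative, $y\leq C(d)\,\cG^{2/(p+1)}$, and
\[
\frac{t-s}2\,y'(s)=-2\cG(s)+\frac2d\int|u|^{p+1}\varpi\ud x.
\]
Hardy's inequality gives $\cG(s)\leq\cG(0+)\leq C(d)\|\nabla u_0\|_2^2$. Divide the identity by $t-s$ and integrate over the positive part of $[t-2\sigma,t-\sigma]$. Since $\varpi\geq e^{-|x-x_0|^2/4\sigma}$ there, this bounds the contribution of $s>0$ to \eqref{eq:morrey}. The contribution of $s<0$ is at most $\sigma^{-d/2}\|u_0\|_{p+1}^{p+1}$.

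If $T_+=\infty$, let $t\to\infty$ in $\cG(s)\geq0$. By Hardy's inequality and dominated convergence, $\cG(s)\to E(u(s))$.
\end{proof}

\section{An A Priori Bound for the Dirichlet Energy}\label{sec:bound}
\begin{prop}\label{prop:bound}
Let $d\geq3$ and $0<t<T_+$. If $\|\nabla u_0\|_2\leq\Lambda$ and $E(u_0)-E(u(t))\leq\Lambda$, then $\|\nabla u(t)\|_2\leq C(d,\Lambda)$.
\end{prop}
\begin{proof}
Implicit constants depend only on $d$ and $\Lambda$. Put
\[
\phi=u(t),\qquad X=\|\nabla\phi\|_2^2,\qquad Y=\|\phi\|_{p+1}^{p+1},\qquad h_\sigma=\sigma^{-\frac{d-2}4}.
\]
Thus $h_\sigma^{p-1}=\sigma^{-1}$ and $h_\sigma^{p+1}=\sigma^{-d/2}$. We write $[\,\cdot\,]_\sigma$ for the average over $s\in[t-2\sigma,t-\sigma]$, and $\|\cdot\|_*$ for the norm of $L^2((0,\infty)\times\R^d,\mathrm d\sigma\,\mathrm dx)$. Define
\[
A_\sigma=-\Delta e^{\sigma\Delta}\phi,\qquad B_\sigma=e^{\sigma\Delta}f(\phi).
\]
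Since $f(\phi)\in\dot H^{-1}$, Plancherel's theorem gives
\begin{equation}\label{eq:planch}
X=2\|A\|_*^2,\qquad Y=2\iint A_\sigma B_\sigma\ud x\ud\sigma.
\end{equation}

\emph{Step 1: Pointwise bounds.} Let
\[
r_\sigma=\sigma^{-1}\big([\,|\phi-u|\,]_\sigma+|u(t-\sigma)-u(t-2\sigma)|\big).
\]
By \eqref{eq:energy} and Hardy's inequality in time,
\[
\int_0^\infty\sigma^{-2}\|\phi-u(t-\sigma)\|_2^2\ud\sigma\leq4\Lambda,\qquad\|\phi-u(t-\sigma)\|_2^2\leq\sigma\Lambda.
\]
Hence $\|r\|_*\lesssim1$ and $\|r_\sigma\|_2\lesssim\sigma^{-1/2}$. The heat kernel $k_\sigma$ satisfies $k_\sigma+\sigma|\Delta k_\sigma|\lesssim k_{2\sigma}$. So Jensen's inequality and \eqref{eq:morrey} give
\begin{equation}\label{eq:Asup}
|A_\sigma|\lesssim e^{2\sigma\Delta}r_\sigma+\sigma^{-1}e^{2\sigma\Delta}[\,|u|\,]_\sigma\lesssim h_\sigma^p.
\end{equation}
Put $\cT(h)=\Delta h+f(h)$. Then
\[
B_\sigma-A_\sigma=e^{\sigma\Delta}[\cT(u)]_\sigma+\Delta e^{\sigma\Delta}[\phi-u]_\sigma+e^{\sigma\Delta}[f(\phi)-f(u)]_\sigma.
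\]
By the equation, $[\cT(u)]_\sigma=\sigma^{-1}(u(t-\sigma)-u(t-2\sigma))+\kappa_\sigma\cT(u_0)$ with $0\leq\kappa_\sigma\leq1$. For $L\geq1$, truncation at height $Lh_\sigma$ gives
\[
|f(\phi)-f(u)|\leq\frac{pL^{p-1}}\sigma|\phi-u|+|\phi|^p\mathbf 1_{\{|\phi|>Lh_\sigma\}}+\frac{|u|^{p+1}}{Lh_\sigma}.
\]
Using \eqref{eq:morrey} again, we obtain
\begin{equation}\label{eq:BA}
|B_\sigma-A_\sigma|\lesssim\tilde r_\sigma+L^{-1}h_\sigma^p+e^{\sigma\Delta}\big(|\phi|^p\mathbf 1_{\{|\phi|>Lh_\sigma\}}\big),
\end{equation}
where $\tilde r_\sigma=L^{p-1}e^{2\sigma\Delta}r_\sigma+|e^{\sigma\Delta}\cT(u_0)|$. Since $\|\cT(u_0)\|_{\dot H^{-1}}\lesssim1$, we have $\|\tilde r\|_*\lesssim L^{p-1}$.

\emph{Step 2: The set where $A$ is large.} Let $0<\epsilon<1$ and $\Omega=\{(\sigma,x):|A_\sigma(x)|>\epsilon h_\sigma^p\}$. Multiply \eqref{eq:BA} by $|A_\sigma|$ and integrate over $\Omega$. For the second term use $h_\sigma^p\leq|A_\sigma|/\epsilon$. For the third use \eqref{eq:Asup} and
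\[
\int_0^\infty h_\sigma^p\mathbf 1_{\{Lh_\sigma<|\phi|\}}\ud\sigma=\frac{4|\phi|}{(d-2)L}.
\]
This gives
\begin{equation}\label{eq:large}
\iint_\Omega|A|\,|B-A|\lesssim L^{p-1}X^{1/2}+\frac X{L\epsilon}+\frac YL.
\end{equation}

\emph{Step 3: The set where $A$ is small.} Put $\Sigma(x)^2=\int_0^\infty A_\sigma(x)^2\ud\sigma$. Splitting the integral at $\sigma_0$ and optimizing,
\[
\int_0^\infty|A_\sigma|\mathbf 1_{\Omega^c}\ud\sigma\lesssim\inf_{\sigma_0>0}\big(\sigma_0^{1/2}\Sigma+\epsilon h_{\sigma_0}\big)\lesssim\epsilon^{2/d}\Sigma^{2/(p+1)}.
\]
The function $\sup_\sigma|B_\sigma|$ is bounded by the Hardy--Littlewood maximal function of $|\phi|^p$. So its $L^q$ norm is $\lesssim Y^{p/(p+1)}$. By H\"older's inequality,
\begin{equation}\label{eq:small}
\iint_{\Omega^c}|AB|\lesssim\epsilon^{2/d}X^{\frac1{p+1}}Y^{\frac p{p+1}}\leq\epsilon^{2/d}(X+Y).
\end{equation}

\emph{Step 4: Conclusion.} From \eqref{eq:planch}, \eqref{eq:large} and \eqref{eq:small},
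\[
Y\leq X+C\Big(\epsilon^{2/d}+\frac1{L\epsilon}\Big)(X+Y)+CL^{p-1}X^{1/2}.
\]
Taking $\epsilon$ small and then $L$ large gives $Y\leq(1+\frac1d)X+C$. Therefore
\[
\frac{\Lambda^2}2\geq E(\phi)=\frac X2-\frac{d-2}{2d}Y\geq\frac{d+2}{2d^2}X-C.\qedhere
\]
\end{proof}

\section{Construction of an Oscillating Solution}\label{sec:construction}
In this section $3\leq d\leq6$ and $Q_\theta$ is the family of Lemma~\ref{lem:chart}. We start the flow at a large time $t_0$ and always assume $t\geq t_0$. Put
\[
s=t+|x|^2,\qquad\mu=\frac1s\Big(\jx^{4-d}+\frac1{\log s}\Big),\qquad\Gamma=\begin{cases}\jx^{-4},&d\neq5,\\ \jx^{-11/3},&d=5.\end{cases}
\]
Since $1-\chi\lesssim|x|^2/s$ and $\mu\lesssim\jx^{-\min(d-2,2)}$, we have
\begin{equation}\label{eq:mu1}
(1-\chi)|Q_\theta|\lesssim\mu,\qquad\jx^{2-d}\big(\jx^{2-d}+\mu\big)^{p-2}\lesssim\Gamma.
\end{equation}
Integration in polar coordinates gives
\begin{equation}\label{eq:mu2}
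\|\Gamma\mu\|_q\lesssim\frac1t,\qquad\int\Gamma\mu^2\ud x\lesssim\frac1{t\log^2t},\qquad\lim_{t\to\infty}\|\mu\|_{p+1}=0.
\end{equation}
For the first bound, $\jx^{4-d}\Gamma\in L^q$ in every case, $\Gamma\in L^q$ if $d\leq5$, and $\|\Gamma/s\|_q\lesssim t^{-1}\log^{2/3}t$ if $d=6$. The integral in the second bound is $O(t^{-3/2})$, $O(t^{-2}\log t)$, $O(t^{-4/3})$ and $O(t^{-1}\log^{-2}t)$ for $d=3,4,5,6$ respectively. All pointwise estimates for $f$ below follow from
\begin{equation}\label{eq:f}
|f'(a)-f'(b)|\lesssim|a-b|\,(|a|+|b|)^{p-2}.
\end{equation}

\subsection{The Approximate Solution}
Let $S(y)=\sin\log\log(e+y)$ for $y\geq0$. For $k\geq1$ we have $|S^{(k)}(y)|\lesssim(e+y)^{-k}/\log(e+y)$. Also $S(ty)-S(t)\to0$ as $t\to\infty$, for each $y>0$.

\begin{lem}[The outer solution]\label{lem:outer}
Let $0<\delta\leq1$ and let $t_0$ be large. There are a function $v\in C([t_0,\infty);\dot H^1)$ and a $C^1$ function $A(t)$, the latter independent of $t_0$, with the following properties.

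$\mathrm{(a)}$ $\partial_tv-\Delta v=f(v)+F$. Here $F=0$ if $d\geq4$, and $F=-\kappa(t)\chi/|x|$ with $|\kappa|\lesssim1/t$ if $d=3$.

$\mathrm{(b)}$ $|v|\lesssim\mu$, and $\|\nabla v(t)\|_2\to0$ as $t\to\infty$, uniformly in $t_0$. If $d=4$, then $\|\nabla v(t)\|_2\lesssim t^{-1/2}$.

$\mathrm{(c)}$ $|\dot A|\lesssim g/t$, and $A(t)/g(t)-\delta'S(t)\to0$ as $t\to\infty$ for some $\delta'\simeq\delta$.

$\mathrm{(d)}$ For $|\theta|\leq\delta_0$ and $0\leq j\leq N$,
\[
\la f'(Q_\theta)v-F,Z_j\ra=\delta_{j0}\dot A+O\Big(\frac{g^{\delta_{j0}}}{t\log^2t}\Big).
\]
\end{lem}
\begin{proof}
We use the elementary heat kernel estimate
\begin{equation}\label{eq:HK}
e^{(t-\tau)\Delta}\big[(\tau+|x|^2)^{-k}\log^{-l}(\tau+|x|^2)\big]\lesssim s^{-k}\log^{-l}s\qquad(0<k<d/2,\ l\geq0,\ e\leq\tau\leq t).
\end{equation}
We first find $w$ with $\partial_tw-\Delta w=F$ that satisfies (b)--(d).

\emph{The case $d\geq4$.} Put $\Phi=\delta S(|x|^2)\log(e+|x|^2)$ if $d=4$, and $\Phi=\delta S(|x|^2)$ if $d=5,6$. Let
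\[
w=e^{t\Delta}\Delta\Phi,\qquad A=c_d\,(e^{t\Delta}\Phi)(0),\qquad c_d=(d-2)|\mathbb S^{d-1}|.
\]
By \eqref{eq:HK}, $|w|\lesssim s^{-1}$ and $|\nabla w|\lesssim s^{-3/2}$, with an additional factor $1/\log s$ in both bounds if $d\geq5$. This gives (b). We have $\dot A=c_dw(t,0)$, and (c) follows from \eqref{eq:g} and dominated convergence. By \eqref{eq:tail1},
\[
\int f'(Q_\theta)Z_j\ud x=-\int\Delta Z_j\ud x=c_d\,\delta_{j0}.
\]
Since $|w(t,x)-w(t,0)|\lesssim t^{-3/2}|x|$ and $|f'(Q_\theta)Z_j|\lesssim\jx^{-d-2}$, we get (d).

\emph{The case $d=3$.} Let $\psi(t,r)$ solve the heat equation on $\R$ with $\psi(0,r)=\delta S(r^2)$. Put
\[
m_*(t)=\psi(t,0),\qquad w=\frac{\psi(t,|x|)-m_*\chi}{|x|},\qquad A=g\,m_*.
\]
Then (c) holds, and $\partial_tw-\Delta w=-\kappa\chi/|x|$ with $\kappa=\dot m_*+m_*/(2t)$. The numerator of $w$ is even in $r$ and vanishes at $r=0$. Its derivative $\partial_t^i\partial_r^k$ is $O(t^{-i-k/2})$. Hence
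\[
|w|\lesssim\frac{|x|}s,\qquad|\partial_tw|\lesssim\frac{|x|}{ts},\qquad\|\nabla w\|_2^2=4\pi\int_0^\infty|\partial_r(\psi-m_*\chi)|^2\ud r\to0,
\]
where the limit uses $\partial_r\psi(0,\cdot)\in L^2(\R)$. This is (b).

By \eqref{eq:tail2}, the spherical mean of $Z_j$ is $\delta_{j0}r^{-1}+O(r^{-3})$ for $r\geq1$. Let $j\geq1$ and write $-F=\Delta w-\partial_tw$. Green's formula and $L_\theta Z_j=0$ give $\int_{B_R}(\Delta w+f'(Q_\theta)w)Z_j\to0$ as $R\to\infty$. Since $w$ is radial,
\[
\Big|\int_{B_R}\partial_tw\,Z_j\ud x\Big|\lesssim\frac1t\int_0^\infty\frac{\mathrm dr}{t+r^2}\lesssim t^{-3/2}.
\]
For $j=0$ we have $\la f'(Q_\theta)w,Z_0\ra=O(1/t)$. By \eqref{eq:g}, $-\la F,Z_0\ra=\kappa(g+O(1))=\dot A+O(1/t)$. As $g\simeq\sqrt t$, this proves (d).

\emph{The nonlinear correction.} We put $v=w+\rho$, where
\[
\rho(t)=\int_{t_0}^te^{(t-\tau)\Delta}f(w+\rho)(\tau)\ud\tau.
\]
In all four dimensions $|w|^{p-1}\lesssim(s\log s)^{-1}$ and $|w|^p\lesssim(s\log s)^{-2}$. Use $(\tau+|x|^2)^{-2}\leq\tau^{-3/4}(\tau+|x|^2)^{-5/4}$ and \eqref{eq:HK}. They show that a source bounded by $(s\log s)^{-2}$ has Duhamel integral $O(s^{-1}\log^{-2}s)$. So for large $t_0$ the right side is a contraction, with constant $O(1/\log t_0)$, on a set $\{|\rho|\leq Cs^{-1}\log^{-2}s\}$. The fixed point satisfies $|\rho|\lesssim\mu$ and contributes $O(t^{-1}\log^{-2}t)$ to (d). Finally,
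\[
\|\nabla\rho(t)\|_2\lesssim\int_{t_0}^t(t-\tau)^{-1/2}\tau^{\frac d4-2}\log^{-2}\tau\ud\tau.
\]
This is $O(\log^{-2}t)$ for $d\leq6$ and $O(t^{-1/2})$ for $d\leq4$.
\end{proof}

Define the approximate solution and its residual by
\[
U(t,\theta)=\chi Q_\theta+v,\qquad\cR=\Delta U+f(U)-\partial_tU,
\]
where $\partial_t$ is taken at fixed $\theta$. We have $|\nabla((1-\chi)Q_\theta)|\lesssim s^{-1}\jx^{3-d}$. Together with \eqref{eq:mu1} and Lemma~\ref{lem:outer}(b), this gives
\begin{equation}\label{eq:UQ}
|U-Q_\theta|\lesssim\mu,\qquad\lim_{t\to\infty}\|U-Q_\theta\|_{\dot H^1}=0,\qquad\|U-Q_\theta\|_{\dot H^1}\lesssim t^{-1/2}\ \text{ if }d=4,
\end{equation}
uniformly in $\theta$ and $t_0$.

\begin{lem}[The residual]\label{lem:residual}
We have $\cR=\chi(\beta Z_0+\cR_1)$, where $\beta=\beta(t,\theta)$ is a scalar and
\begin{equation}\label{eq:R1}
|\beta|\lesssim\frac1t,\qquad|\cR_1|\lesssim\frac{\jx^{2-d}}{t|x|}+\Gamma\mu.
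\end{equation}
Moreover,
\begin{equation}\label{eq:R2}
\la\cR,Z_j\ra=\delta_{j0}(\dot A-\dot g\,\theta_0)+O\Big(\frac{g^{\delta_{j0}}}{t\log^2t}\Big).
\end{equation}
\end{lem}
\begin{proof}
We drop the index $\theta$. By Lemma~\ref{lem:outer}(a),
\begin{align*}
\cR&=(\Delta-\partial_t)(\chi Q)+f(U)-f(v)-F\\
&=-\frac\chi t\Big(x\cdot\nabla Q+\frac d2Q\Big)-F+\big(f(U)-f(v)-\chi f(Q)\big).
\end{align*}
By \eqref{eq:tail1}, $x\cdot\nabla Q+\frac d2Q=\frac{4-d}2\theta_0Z_0+O(\jx^{1-d})$. If $d=3$, then also $|x|^{-1}=Z_0+O(|x|^{-1}\jx^{-1})$. By \eqref{eq:f} and \eqref{eq:mu1},
\[
|f(U)-f(v)-\chi f(Q)|\lesssim\chi|Q||v|(|Q|+|v|)^{p-2}+\chi(1-\chi)|Q|^p\lesssim\chi\Gamma\mu.
\]
This proves \eqref{eq:R1}. Next, $\la\Delta(\chi Q),Z_j\ra=-\la f'(Q)(U-v),Z_j\ra$ and $\la f(Q),Z_j\ra=0$. Hence
\begin{align*}
\la\cR,Z_j\ra={}&-\la Q\,\partial_t\chi,Z_j\ra+\la f'(Q)v-F,Z_j\ra\\
&+\la f(U)-f(Q)-f'(Q)(U-Q)-f(v),Z_j\ra.
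\end{align*}
The last term is $O(\int\Gamma\mu^2)$. So \eqref{eq:R2} follows from \eqref{eq:G2}, \eqref{eq:mu2} and Lemma~\ref{lem:outer}(d).
\end{proof}

\subsection{Modulation and Energy Estimates}
We fix constants in the following order: $M$ large, $\delta_1$ small, $K$ large, $\delta$ small, and finally $t_0$ large with $S(t_0)=0$. Implicit constants are independent of all five. We write $o(1)$ for a quantity that tends to zero as $t_0\to\infty$, uniformly in $t\geq t_0$, with the other constants fixed. Put
\[
(\ell,\omega)=\begin{cases}(t^{1/4}\log t,\ t^{-1/3}),&d\neq4,\\ (t^{1/2}/\log t,\ \log^{-2}t),&d=4.\end{cases}
\]
In both cases $t^{1/4}\log t\lesssim\ell$ and $\ell^2\lesssim t\omega$.

The functions $Y_i,\Psi_j$ are linearly independent, as one sees by pairing with the $Z_k|_{\theta=0}$. So we may fix $\tilde Y_i\in C_c^\infty$ with $\la\tilde Y_i,Y_k\ra=\delta_{ik}$ and $\la\tilde Y_i,\Psi_j\ra=0$. For $\alpha^0\in\R^n$ with $|\alpha^0|\leq t_0^{-1/2}$, let $u$ solve the equation in \eqref{eq:NLH} with
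\begin{equation}\label{eq:data}
u(t_0)=U(t_0,0)+\sum_i\alpha_i^0\tilde Y_i\in\dot H^1\cap L^\infty.
\end{equation}
Our first bootstrap hypothesis is
\begin{equation}\label{B1}
\|u(t)-Q_0\|_{\dot H^1}\leq\delta_1.\tag{B1}
\end{equation}
While it holds, the implicit function theorem gives a unique small $\theta(t)$, of class $C^1$ for $t>t_0$, such that
\[
\eta=u-U(t,\theta(t))\quad\text{satisfies}\quad\la\eta,\Psi_j\ra=0\qquad(0\leq j\leq N).
\]
We have $\theta(t_0)=0$ and $|\theta|+\|\eta\|_{\dot H^1}+\|\mu\|_{p+1}+1/t\lesssim\delta_1$. The equation for $\eta$ is
\begin{equation}\label{eq:eta}
\partial_t\eta=-L_\theta\eta-\chi\,\dot\theta\cdot Z+\cR+\cN,\qquad\cN=f(U+\eta)-f(U)-f'(Q_\theta)\eta.
\end{equation}

On a compact time interval, $u-v$ solves a linear heat equation with bounded potential, source $-F$ and initial value $O(\chi)$. Since $\chi$ is a supersolution of the heat equation, $|\eta|\leq C\chi$ on that interval. By interior estimates, the derivatives of $\eta$ that occur below are $O(\chi^{3/4})$ for large $|x|$, locally in $t>t_0$. This justifies the following computations, and it shows that the quantities defined next are continuous in $(t,\alpha^0)$. Put
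\[
\zeta=\chi^{-1/2}\eta,\qquad D=\|\nabla\zeta\|_2,\qquad\alpha_i=\la\eta,Y_i\ra,\qquad I=\min_{\gamma\in\R^{N+1}}\int\frac{(\eta-\chi\,\gamma\cdot Z)^2}{\chi}\ud x.
\]
From now on $\gamma=\gamma(t)$ is the minimizer and $\xi=\eta/\chi-\gamma\cdot Z$. Thus
\[
(G\gamma)_j=\la\eta,Z_j\ra,\qquad\la\chi\xi,Z_j\ra=0,\qquad I=\int\chi\xi^2,\qquad\|\zeta\|_2^2=I+\gamma^TG\gamma.
\]
By the inequalities of Hardy and Sobolev, $\|\eta\|_{\dot H^1}+\|\zeta\|_{p+1}\lesssim D$. At the initial time,
\begin{equation}\label{eq:init}
\alpha(t_0)=\alpha^0,\qquad I(t_0)+D(t_0)^2\leq C_*|\alpha^0|^2\leq C_*/t_0,
\end{equation}
with $C_*$ independent of the five constants. The second bootstrap hypothesis is
\begin{equation}\label{B2}
tI(t)+\int_{t_0}^t\tau D(\tau)^2\ud\tau\leq Kt\,\omega(t).\tag{B2}
\end{equation}

\begin{lem}\label{lem:basic}
Assume \eqref{B1}, and put $\Xi=\max_{j,k}|\la\chi\xi,\partial_{\theta_k}Z_j\ra|$. Then
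\begin{gather}
|\gamma|+\Xi\lesssim I^{1/2},\qquad\Xi+|\gamma|\int\chi\jx^{3-2d}\ud x\lesssim\ell D,\label{eq:gam1}\\
|\gamma|\lesssim t^{1/8}D+t^{-1/8}I^{1/2}\quad\text{if }d\neq4,\label{eq:gam2}\\
\Big|\int\frac{\eta\,\cN}\chi\Big|\lesssim\delta_1D^2,\qquad|\la\cN,Z_j\ra|\lesssim D^2+\frac Dt,\label{eq:N}\\
|\dot\theta|\lesssim D+\frac1t,\qquad|\dot\alpha_i-e_i\alpha_i|\lesssim\delta_1D+\frac1t.\label{eq:rough}
\end{gather}
Moreover, for some $c>0$,
\begin{equation}\label{eq:Eexp}
c\|u-Q_\theta\|_{\dot H^1}^2-C|\alpha|^2-Ct^{-2}\leq E(u)-E(Q_0)\leq C\|u-Q_\theta\|_{\dot H^1}^2.
\end{equation}
\end{lem}
\begin{proof}
Pairing $\eta=\chi\xi+\chi\gamma\cdot Z$ with the $\Psi_j$ gives $|\gamma|\lesssim I^{1/2}$. Since $\jx^{1-d}\in L^2$, \eqref{eq:decay} gives $\Xi\lesssim I^{1/2}$. Next,
\begin{equation}\label{eq:Lq}
\|\chi^{1/2}\jx^{1-d}\|_q\lesssim t^{1/4},\qquad\frac{\|\chi^{1/2}\jx^{2-d}\|_q}{g}\lesssim\begin{cases}t^{1/4},&d\neq4,\\ \ell,&d=4.\end{cases}
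\end{equation}
We have $|(G\gamma)_j|\lesssim\|\chi^{1/2}Z_j\|_qD$. So \eqref{eq:G3} gives $|\gamma|\lesssim t^{1/4}D$ if $d\neq4$, and $|\gamma|\lesssim\ell D$ if $d=4$. The integral $\int\chi\jx^{3-2d}$ is $\simeq\log t$ if $d=3$ and $\simeq1$ otherwise. Writing $\chi\xi=\eta-\chi\gamma\cdot Z$ in the definition of $\Xi$ completes the proof of \eqref{eq:gam1}.

For \eqref{eq:gam2}, let $t'=\sqrt t$ and $\chi'=\chi(t',\cdot)\leq\chi$. Then
\[
(G(t',\theta)\gamma)_j=\int\chi'\chi^{-1/2}Z_j\,\zeta-\int\chi'Z_j\,\xi.
\]
By \eqref{eq:Lq} at time $t'$, the first integral is $O(g(t')^{\delta_{j0}}t^{1/8}D)$. If $j\geq1$ or $d\geq5$, the second equals $\int(\chi'-\chi)Z_j\xi$. Since $0\leq\chi-\chi'\leq\chi(1-\chi')$, it is at most
\[
\|(1-\chi')Z_j\|_2\,I^{1/2}\lesssim t^{-1/8}I^{1/2}
\]
in absolute value. If $j=0$ and $d=3$, it is at most $\|\sqrt{\chi'}\,Z_0\|_2I^{1/2}\lesssim g(t')t^{-1/8}I^{1/2}$. Now apply \eqref{eq:G3} at time $t'$.

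By \eqref{eq:f} and \eqref{eq:UQ}, $|\cN|\lesssim(V_1+V_2)|\eta|$, where
\[
V_1=\mu(|Q_\theta|+\mu)^{p-2},\qquad V_2=|\eta|(|Q_\theta|+\mu+|\eta|)^{p-2}.
\]
We have $\|V_1+V_2\|_{d/2}\lesssim\delta_1$. This gives the first bound in \eqref{eq:N}, and also $\|\cN\|_q\lesssim\delta_1D$. The second bound follows from $V_1|Z_j|\lesssim\Gamma\mu$, \eqref{eq:mu2} and H\"older's inequality.

Pairing \eqref{eq:eta} with the $\Psi_j$ and using \eqref{eq:R1} gives the bound on $\dot\theta$. Pairing it with $Y_i$ gives the bound on $\dot\alpha_i$, because $\la\chi Z_j,Y_i\ra=O(\delta_1)$ and $\|(L_\theta-L_0)Y_i\|_q\lesssim\delta_1$.

Finally, let $h=u-Q_\theta$. Then $E(u)-E(Q_0)=\frac12\la L_\theta h,h\ra+O(\|h\|_{\dot H^1}^3)$. By \eqref{eq:UQ}, $\la h,Y_i\ra=\alpha_i+O(1/t)$ and $\la h,\Psi_j\ra=O(1/t)$. So \eqref{eq:Eexp} follows from \eqref{eq:coer1}.
\end{proof}

Put $\dot Z_j=\sum_k\dot\theta_k\partial_{\theta_k}Z_j$ and $\cP=\la\chi\xi,\gamma\cdot\dot Z\ra$, so that
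\begin{equation}\label{eq:P}
|\cP|\lesssim|\gamma|\,\Xi\,|\dot\theta|.
\end{equation}

\begin{lem}[Weighted energy inequality]\label{lem:energy}
Assume \eqref{B1} and \eqref{B2}, and put $\tilde I=I-M|\alpha|^2$. Then
\begin{align}
\dot I+\frac It+c_1D^2&\leq C|\alpha|^2+\frac{C\omega}t+2|\cP|,\label{eq:I}\\
\frac{\mathrm d\tilde I}{\mathrm dt}+\frac It+\frac{c_1}2D^2+|\alpha|^2&\leq\frac{C\omega}t+2|\cP|.\label{eq:J}
\end{align}
\end{lem}
\begin{proof}
Since $\gamma$ is a minimizer, we may differentiate $I$ with $\gamma$ frozen:
\[
\frac12\dot I=\int\xi\,\partial_t\eta-\int\frac{|x|^2}{8t^2}\zeta^2+\frac12\gamma^T(\partial_tG)\gamma-\cP.
\]
Insert \eqref{eq:eta}. The terms $\chi\dot\theta\cdot Z$ and $\chi\beta Z_0$ drop out, because $\la\chi\xi,Z_j\ra=0$. Since $L_\theta Z_j=0$,
\[
\int\xi L_\theta\eta=\int\frac\eta\chi L_\theta\eta=\la L_\theta\zeta,\zeta\ra-\int\frac{|x|^2}{16t^2}\zeta^2.
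\]
Therefore
\[
\frac12\dot I=-\la L_\theta\zeta,\zeta\ra-\int\frac{|x|^2}{16t^2}\zeta^2+\frac12\gamma^T(\partial_tG)\gamma+\int\chi\xi\cR_1+\int\xi\cN-\cP.
\]
We have $\la\zeta,Y_i\ra=\alpha_i+O(D/t)$ and $\la\zeta,\Psi_j\ra=O(D/t)$. By \eqref{eq:coer2} and \eqref{eq:G3}, the sum of the first three terms is at most
\[
-\frac I{2t}-(c_1-o(1))D^2+C|\alpha|^2.
\]
By \eqref{eq:R1}, \eqref{eq:mu2} and \eqref{eq:gam1},
\[
\Big|\int\chi\xi\cR_1\Big|\lesssim\|\chi^{1/2}\cR_1\|_qD+|\gamma|\int\chi|\cR_1||Z|\lesssim\frac{\ell D}t.
\]
Since $|\gamma|\lesssim I^{1/2}=o(1)$, \eqref{eq:N} gives $|\int\xi\cN|\lesssim\delta_1D^2+D/t$. Young's inequality and $\ell^2\lesssim t\omega$ now give \eqref{eq:I}.

By \eqref{eq:rough}, $\frac{\mathrm d}{\mathrm dt}|\alpha|^2\geq(\min_ie_i)|\alpha|^2-C\delta_1^2D^2-Ct^{-2}$. Subtracting $M$ times this from \eqref{eq:I} gives \eqref{eq:J}, provided that $M$ is large and $M\delta_1^2$ is small.
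\end{proof}

\subsection{The Bootstrap Argument}
We require $M>C_*+1$ and define
\[
\cK_1=M|\alpha|^2-I-\frac1t,\qquad\cK_2=E(Q_0)-E(u(t))-\frac1t,\qquad\cK=\max(\cK_1,\cK_2).
\]
The second function is needed only when $d=4$, but it is harmless in the other dimensions.

\begin{lem}\label{lem:bootstrap}
Suppose that \eqref{B1}, \eqref{B2} and $\cK\leq0$ hold on $[t_0,T]$. Then \eqref{B1} and \eqref{B2} hold there with $\delta_1/2$ and $K/2$ in place of $\delta_1$ and $K$. Moreover, $\vartheta=\theta+\gamma$ satisfies
\begin{equation}\label{eq:motion}
\int_{t_0}^T|\dot\vartheta'|\ud t=o(1),\qquad\vartheta_0(t)=\nu(t)\big(\delta'S(t)+o(1)\big)\quad\text{with }\nu(t)\simeq1,
\end{equation}
uniformly in $T$.
\end{lem}
\begin{proof}
\emph{Step 1: A better bound for $\dot\theta$ when $d=4$.} We claim that in this dimension
\begin{equation}\label{eq:d4}
\int_\tau^T|\dot\theta|^2\ud t\lesssim\frac1\tau\qquad(t_0\leq\tau\leq T).
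\end{equation}
By \eqref{eq:Eexp} and \eqref{eq:UQ}, $E(u(t))-E(Q_0)\lesssim D(t)^2+1/t$. The left side is nonincreasing. If $\tau\geq2t_0$, we average over $[\tau/2,\tau]$ and use \eqref{B2} with $K\omega\leq1$. If $\tau<2t_0$, we use \eqref{eq:init}. In both cases $E(u(\tau))-E(Q_0)\lesssim1/\tau$. Since $\cK_2(T)\leq0$, the energy identity gives $\int_\tau^T\|\partial_tu\|_2^2\lesssim1/\tau$.

Differentiating $\la u-U,\Psi_j\ra=0$ and using Lemma~\ref{lem:outer}(a),(b) gives $|\dot\theta|\lesssim\|\partial_tu\|_2+1/t$. This proves \eqref{eq:d4}.

\emph{Step 2: Improvement of \eqref{B2}.} We first show that
\begin{equation}\label{eq:Pint}
\int_{t_0}^t\tau|\cP|\ud\tau\leq\frac{c_1}8\int_{t_0}^t\tau D^2\ud\tau+t\omega(t).
\end{equation}
If $d\neq4$, then \eqref{eq:gam1}, \eqref{eq:gam2} and \eqref{B2} give
\[
|\gamma|\,\Xi\lesssim t^{1/8}D\cdot I^{1/2}+t^{-1/8}I^{1/2}\cdot\ell D\lesssim K^{1/2}t^{-1/24}(\log t)D.
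\]
So $|\cP|\leq o(1)(D^2+t^{-2})$ by \eqref{eq:P} and \eqref{eq:rough}, and \eqref{eq:Pint} follows. If $d=4$, then
\[
|\cP|\leq C\ell D\,I^{1/2}|\dot\theta|\leq\frac{c_1}8D^2+CKt\omega^2|\dot\theta|^2.
\]
Summing \eqref{eq:d4} over dyadic intervals gives $\int_{t_0}^t\tau^2\omega^2|\dot\theta|^2\ud\tau\lesssim t\omega(t)^2$. Since $K\omega=o(1)$, \eqref{eq:Pint} holds in this case too.

Now multiply \eqref{eq:J} by $t$, use $\tilde I\leq I$, and integrate. We have $t_0\tilde I(t_0)\leq C_*$, and $t\tilde I(t)\geq-1$ because $\cK_1\leq0$. With \eqref{eq:Pint} we obtain
\[
\int_{t_0}^t\tau(D^2+|\alpha|^2)\ud\tau\lesssim t\omega(t).
\]
Multiplying \eqref{eq:I} by $t$ and integrating then gives $tI\lesssim t\omega$. These constants do not depend on $K$, so \eqref{B2} holds with $K/2$ if $K$ is large.

\emph{Step 3: The motion of the parameters.} Differentiate $(G\gamma)_j=\la\eta,Z_j\ra$ and use \eqref{eq:eta} and $L_\theta Z_j=0$. This gives
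\[
(G\dot\vartheta)_j=\la\cR,Z_j\ra-((\partial_tG)\gamma)_j+\la\cN,Z_j\ra+\la\chi\xi,\dot Z_j\ra-\la\chi Z_j,\gamma\cdot\dot Z\ra.
\]
Put
\[
\cE=D^2+\ell D\Big(|\dot\theta|+\frac1t\Big)+\frac1{t\log^2t}.
\]
By \eqref{eq:R2}, \eqref{eq:G2}, \eqref{eq:N} and \eqref{eq:gam1},
\begin{equation}\label{eq:ODE}
(G\dot\vartheta)_j=\delta_{j0}(\dot A-\dot g\,\vartheta_0)+O(g^{\delta_{j0}}\cE).
\end{equation}
On an interval $[\tau,2\tau]\cap[t_0,T]$ we have $\int D^2\lesssim K\omega(\tau)$. The integral of $(|\dot\theta|+1/t)^2$ there is $O(K\omega(\tau))$ if $d\neq4$, by \eqref{eq:rough}. It is $O(1/\tau)$ if $d=4$, by \eqref{eq:d4}. In both cases the Cauchy--Schwarz inequality gives $\int\cE\lesssim K\log^{-2}\tau$ on this interval. Hence
\[
\int_{t_0}^T\cE\ud t\lesssim\frac K{\log t_0}=o(1).
\]

By \eqref{eq:ODE} and \eqref{eq:G3}, $|\dot\vartheta|\lesssim1/t+\cE$. For $j\geq1$ we have $G_{j0}=O(t^{-1/2})$, so the rows $j\geq1$ of \eqref{eq:ODE} give $|\dot\vartheta'|\lesssim\cE$. This is the first part of \eqref{eq:motion}. Next let
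\[
\Theta(t)=\int_0^{\vartheta_0(t)}\big(g(t)+H_{00}(y,\vartheta'(t))\big)\ud y.
\]
By \eqref{eq:G1}, $\vartheta_0=\nu\Theta/g$ with $\nu\simeq1$. Also
\[
\dot\Theta=\dot g\,\vartheta_0+(G\dot\vartheta)_0+O\big((|\gamma|+t^{-1/2})|\dot\vartheta|+|\dot\vartheta'|\big)=\dot A+O(g\cE),
\]
where we used $|\gamma|/t\lesssim\cE$. At $t=t_0$, both $\Theta/g$ and $A/g$ are $o(1)$, because $\theta(t_0)=0$, $\gamma=o(1)$ and $S(t_0)=0$. Since $g$ is increasing, $|\Theta-A|\leq o(1)g$ on $[t_0,T]$. Lemma~\ref{lem:outer}(c) now gives the second part of \eqref{eq:motion}.

\emph{Step 4: Improvement of \eqref{B1}.} By \eqref{eq:motion}, $|\theta|\lesssim\delta$. We have $|\alpha|=o(1)$ because $\cK_1\leq0$, and $E(u(t))\leq E(u(t_0))=E(Q_0)+o(1)$. So \eqref{eq:Eexp} gives $\|u-Q_\theta\|_{\dot H^1}=o(1)$. Hence $\|u-Q_0\|_{\dot H^1}\lesssim\delta$, which improves \eqref{B1} if $\delta$ is small.
\end{proof}

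\begin{prop}\label{prop:trapped}
For some $\alpha^0$, the solution with data \eqref{eq:data} is global and satisfies \eqref{B1}, \eqref{B2} and $\cK<0$ for all $t\geq t_0$.
\end{prop}
\begin{proof}
The hypotheses \eqref{B1} and \eqref{B2} hold strictly at $t_0$. By Lemma~\ref{lem:bootstrap} and Section~\ref{sec:known}, the solution exists and satisfies them strictly for as long as $\cK\leq0$. Suppose that the proposition is false. Then, for every $\alpha^0$ in the closed ball of radius $t_0^{-1/2}$, there is a first time $T^*(\alpha^0)\geq t_0$ at which $\cK\geq0$. The solution satisfies \eqref{B1} and \eqref{B2} slightly beyond $T^*$.

We claim that $\cK>0$ immediately after $T^*$. The function $\cK_2$ is strictly increasing by \eqref{eq:energy}. For $\cK_1$, the bounds \eqref{eq:P}, \eqref{eq:gam1} and \eqref{eq:rough} give
\[
2|\cP|\leq CI\Big(D+\frac1t\Big)\leq\frac{c_1}2D^2+o(1)I.
\]
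So \eqref{eq:J} gives $\dot\cK_1\geq|\alpha|^2-o(1)(I+1/t)$. This is positive whenever $\cK_1\geq-1/(2t)$, which proves the claim. By continuous dependence on the data, $T^*$ is therefore continuous in $\alpha^0$.

Next, $\alpha(T^*)\neq0$. This is clear if $\cK_1(T^*)\geq0$. If $\cK_2(T^*)\geq0$, then \eqref{eq:Eexp} gives $C|\alpha|^2\geq t^{-1}-Ct^{-2}>0$ at $t=T^*$.

Finally, if $|\alpha^0|=t_0^{-1/2}$, then $\cK_1(t_0)>0$ by \eqref{eq:init} and the choice of $M$. In that case $T^*=t_0$ and $\alpha(T^*)=\alpha^0$. Thus $\alpha^0\mapsto\alpha(T^*(\alpha^0))$ is a continuous map of a closed ball into $\R^n\setminus\{0\}$ that is the identity on the boundary. This contradicts Brouwer's theorem.
\end{proof}

\section{Proofs of the Main Results}
\begin{proof}[Proof of Theorem~\ref{thm:A}]
If $T_+=\infty$, then $E_+\geq0$ by Lemma~\ref{lem:GK}. So $E_+>-\infty$ unless (i) holds. If $E_+>-\infty$, then for all $t<T_+$,
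\[
E(u_0)-E(u(t))\leq\tfrac12\|\nabla u_0\|_2^2+\max(-E_+,0).
\]
Proposition~\ref{prop:bound} gives the bound in (ii), with the stated dependence of the constant, and Theorem~\ref{thm:aryan} gives the decomposition. By Sobolev's inequality, (i) and (ii) exclude each other.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:B}]
Regard $z=(a,\lambda)$ as a point of the hyperbolic upper half-space, with distance $\varrho$. This distance is invariant under translations and dilations. Orthogonality means $\varrho(z_j,z_k)\to\infty$, and $z\mapsto\widetilde W[z]\in\dot H^1$ is uniformly continuous.

We need the following uniqueness property. Suppose that $(z_{j,n})$ and $(z'_{j,n})$, $1\leq j\leq J$, are orthogonal and that
\[
\sum_j\widetilde W[z_{j,n}]-\sum_j\widetilde W[z'_{j,n}]\to0\quad\text{in }\dot H^1.
\]
Then $\varrho(z_{j,n},z'_{j,n})\to0$ after a permutation depending on $n$. To see this, rescale so that $z_{j,n}=(0,1)$ and pass to weak limits along a subsequence. The first sum tends to $\widetilde W$. The second tends either to $0$ or to $\widetilde W[z]$, where $z$ is the limit of one of the rescaled $z'_{k,n}$. Hence the second case occurs and $z=(0,1)$.

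By Theorems~\ref{thm:A} and~\ref{thm:aryan}, there are orthogonal parameters $z_j(t)$, possibly discontinuous, with $u(t)-u^*-\sum_j\widetilde W[z_j(t)]\to0$. Otherwise some sequence of times would have no subsequence satisfying \eqref{eq:decomp} with $J$ copies of $\widetilde W$. Choose $t_n\uparrow T_+$ such that the oscillation of $u$ in $\dot H^1$ on $[t_n,t_{n+1}]$ tends to zero. By uniqueness, after relabelling inductively, $\varrho(z_j(t_n),z_j(t_{n+1}))\to0$. Joining consecutive points by geodesics gives continuous orthogonal parameters for which the decomposition still holds.

Comparing with \eqref{eq:decomp} and using uniqueness again gives $\dist(a_j(t),\cS)+\lambda_j(t)=o(R(t))$. If $T_+<\infty$, then $a_j(t)$ converges to a single point of $\cS$, because $a_j$ is continuous and $\cS$ is finite.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
Take $\delta_1\leq\varepsilon$ and let $u$ be the solution of Proposition~\ref{prop:trapped}. It is defined for $t\geq t_0$, and a translation in time makes it start at $t=0$. The bound in (i) is \eqref{B1}.

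By \eqref{B2}, $D(t_n)\to0$ along some sequence $t_n\to\infty$. By \eqref{eq:UQ}, \eqref{eq:Eexp} and the monotonicity of the energy, $E(u(t))\to E(Q_0)$. Also $I\to0$, so $\gamma\to0$, and $\alpha\to0$ because $\cK_1<0$. Using \eqref{eq:Eexp} once more,
\[
\|u(t)-Q_{\theta(t)}\|_{\dot H^1}\to0\qquad\text{as }t\to\infty.
\]
In particular the orbit is relatively compact. By \eqref{eq:motion}, $\theta'(t)$ converges to some $\theta'_\infty$. Since $S$ takes both values $\pm1$ at arbitrarily large times, \eqref{eq:motion} also gives
\[
b_-:=\liminf_{t\to\infty}\theta_0(t)<0<\limsup_{t\to\infty}\theta_0(t)=:b_+.
\]
As $\theta_0$ is continuous, the $\omega$-limit set consists exactly of the bubbles $W^b=Q_{(b,\theta'_\infty)}$ with $b_-\leq b\leq b_+$. By Lemma~\ref{lem:chart}(b), $m(W^b)=b$. This proves (ii).

The quantity $|m(W)|\,\|W\|_\infty$ is unchanged by translations, dilations, orthogonal maps and change of sign. Along the arc it is continuous and vanishes only at $b=0$. So it takes a continuum of values, and the arc contains uncountably many pairwise inequivalent bubbles.

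Suppose finally that \eqref{eq:SR} holds. Then $J\geq1$. Fix $b$ and choose $t_n\to\infty$ such that $u(t_n)\to W^b$ and such that $\iota_1(t_n)$ and $O_1(t_n)$ converge. Undo the translation and dilation $(a_1(t_n),\lambda_1(t_n))$. By orthogonality, the right side of \eqref{eq:SR} converges weakly to a bubble equivalent to $W_1$. Along a subsequence, the left side converges weakly either to $0$ or to a translate and dilate of $W^b$. Hence $W^b$ is equivalent to $W_1$ for every $b$, which contradicts the previous paragraph.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Aryan} S. Aryan, \emph{Continuous-in-time bubbling for the energy-critical heat flow}, arXiv:2512.18840.
\bibitem{AryanRad} S. Aryan, \emph{Soliton resolution for the energy-critical nonlinear heat equation in the radial case}, arXiv:2405.06005.
\bibitem{BC} H. Brezis and T. Cazenave, \emph{A nonlinear heat equation with singular initial data}, J. Anal. Math. 68 (1996).
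\bibitem{CHS} X. Chen, J. Holmer and S. Shen, \emph{A counterexample to fixed-profile soliton resolution for the three-dimensional quintic wave equation}, arXiv:2611.17291.
\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, \emph{Dynamics near the ground state for the energy critical nonlinear heat equation in large dimensions}, Comm. Math. Phys. 352 (2017).
\bibitem{CMM} R. C\^ote, Y. Martel and F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{dPMPP} M. del Pino, M. Musso, F. Pacard and A. Pistoia, \emph{Large energy entire solutions for the Yamabe equation}, J. Differential Equations 251 (2011).
\bibitem{dPMW} M. del Pino, M. Musso and J. Wei, \emph{Infinite-time blow-up for the 3-dimensional energy-critical heat equation}, Anal. PDE 13 (2020).
\bibitem{DKM} T. Duyckaerts, C. Kenig and F. Merle, \emph{Solutions of the focusing nonradial critical wave equation with the compactness property}, Ann. Sc. Norm. Super. Pisa Cl. Sci. 15 (2016).
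\bibitem{EK} M. Escobedo and O. Kavian, \emph{Variational problems related to self-similar solutions of the heat equation}, Nonlinear Anal. 11 (1987).
\bibitem{FK} M. Fila and J. R. King, \emph{Grow up and slow decay in the critical Sobolev case}, Netw. Heterog. Media 7 (2012).
\bibitem{GK} Y. Giga and R. V. Kohn, \emph{Characterizing blowup using similarity variables}, Indiana Univ. Math. J. 36 (1987).
\bibitem{GNT} S. Gustafson, K. Nakanishi and T.-P. Tsai, \emph{Asymptotic stability, concentration, and oscillation in harmonic map heat-flow, Landau--Lifshitz, and Schr\"odinger maps on $\R^2$}, Comm. Math. Phys. 300 (2010).
\bibitem{Harada} J. Harada, \emph{Oscillatory behavior of solutions to the critical Fujita equation in 6D}, preprint (2025).
\bibitem{HZ} J. Harada and Q. Zhang, \emph{One-bubble solution with maximum points escaping to infinity for the energy-critical heat equation in $\R^5$}, arXiv:2609.18370.
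\bibitem{Hedberg} L. I. Hedberg, \emph{On certain convolution inequalities}, Proc. Amer. Math. Soc. 36 (1972).
\bibitem{Ishiwata} M. Ishiwata, \emph{On a potential-well type result and global bounds of solutions for semilinear parabolic equation involving critical Sobolev exponent}, RIMS K\^oky\^uroku 2082 (2018).
\bibitem{JLS} J. Jendrej, A. Lawrie and W. Schlag, \emph{Continuous in time bubble decomposition for the harmonic map heat flow}, Forum Math. Pi 13 (2025).
\bibitem{KM} K. Kim and F. Merle, \emph{Rigidity results in multi-bubble dynamics for non-radial energy-critical heat equation}, arXiv:2601.12517.
\bibitem{MTZ} H. Miura, J. Takahashi and Y. Zhou, \emph{Type I blow-up and energy collapsing for the energy-critical nonlinear heat equation in higher dimensions}, arXiv:2612.41244.
\bibitem{MW} M. Musso and J. Wei, \emph{Nondegeneracy of nodal solutions to the critical Yamabe problem}, Comm. Math. Phys. 340 (2015); arXiv:1406.5938.
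\bibitem{PY} P. Pol\'a\v cik and E. Yanagida, \emph{On bounded and unbounded global solutions of a supercritical semilinear heat equation}, Math. Ann. 327 (2003).
\bibitem{QS} P. Quittner and P. Souplet, \emph{Superlinear Parabolic Problems}, 2nd ed., Birkh\"auser, 2019.
\bibitem{RR} P. Rapha\"el and I. Rodnianski, \emph{Stable blow up dynamics for the critical co-rotational wave maps and equivariant Yang--Mills problems}, Publ. Math. IH\'ES 115 (2012).
\bibitem{Schweyer} R. Schweyer, \emph{Type II blow-up for the four dimensional energy critical semi linear heat equation}, J. Funct. Anal. 263 (2012).
\bibitem{Struwe} M. Struwe, \emph{A global compactness result for elliptic boundary value problems involving limiting nonlinearities}, Math. Z. 187 (1984).
\bibitem{Topping} P. Topping, \emph{Winding behaviour of finite-time singularities of the harmonic map heat flow}, Math. Z. 247 (2004).
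\bibitem{WZZ} J. Wei, Q. Zhang and Y. Zhou, \emph{On Fila--King conjecture in dimension four}, J. Differential Equations 398 (2024).
\end{thebibliography}
\end{document}
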